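\documentclass[a4paper,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cH}{\check H}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\dist}{d}

\newtheorem{alphtheorem}{Theorem}
\renewcommand{\thealphtheorem}{\Alph{alphtheorem}}
\newtheorem{alphcorollary}[alphtheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{claim*}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{convention}[theorem]{Convention}

\title[The homeomorphism problem for boundaries]{The homeomorphism problem for boundaries of hyperbolic groups is $\Sigma^1_1$-complete}
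\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a torsion-free hyperbolic group $\Gamma_0$ such that the set of hyperbolic groups whose boundary is homeomorphic to $\partial\Gamma_0$ is $\Sigma^1_1$-complete. The topological classification of Gromov boundaries therefore has the greatest complexity that its definition allows. As a consequence, there are hyperbolic groups whose boundaries are homeomorphic, but not by any homeomorphism with a computable two-sided modulus of continuity.

The proof encodes infinite systems of linear equations in singular $3$-manifolds. Its main ingredient is a flexibility theorem for the boundaries of reflection groups built on such spaces.
\end{abstract}

\maketitle

\section*{Introduction}

The Gromov boundary is the most basic quasi-isometry invariant of a hyperbolic group, and sorting groups by the topology of their boundaries is the usual first step in understanding their geometry. For general hyperbolic spaces, one expects no classification of any kind. In realising every countable group as a quasi-isometry group, Heim, MacManus and Mineh \cite{HMM} encode graphs in proper geodesic spaces so that the quasi-isometry class of the space remembers the graph, and the space is hyperbolic whenever the graph is. Their construction takes an infinite amount of data as input. The aim of this article is to determine how much complexity remains for hyperbolic \emph{groups}, which are given by finite presentations.

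There are reasons to hope for a tame answer. The isomorphism problem for hyperbolic groups is solvable \cite{Sela,DG}, and their boundaries admit finite recursive descriptions \cite{CP}; see also \cite{Gold}. Several classes of boundaries have been identified by simple criteria, including one-dimensional boundaries without local cut points \cite{KK} and trees of manifolds \cite{Fis,Sw}. We show that the general problem is nevertheless as hard as it could possibly be.

\begin{alphtheorem}\label{thm:main}
There is a one-ended torsion-free hyperbolic group $\Gamma_0$ such that the set of finite presentations of hyperbolic groups $\Gamma$ with $\partial\Gamma$ homeomorphic to $\partial\Gamma_0$ is $\Sigma^1_1$-complete. This remains true if $\Gamma$ is required to be one-ended and torsion-free.
\end{alphtheorem}

Recall that a set of integers is $\Sigma^1_1$ if it is defined by asserting the existence of a function $\N\to\N$ with an arithmetical property. A $\Sigma^1_1$-complete set is much worse than undecidable. It cannot be decided using the halting problem, or any iterate of it along a computable ordinal, and it cannot be defined in first-order arithmetic. Thus no arithmetical condition on a group characterises those with boundary $\partial\Gamma_0$, and boundaries have no complete invariant that can be computed and compared by hyperarithmetical means.

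The theorem also has a purely geometric consequence. Call $\nu\colon\N\to\N$ a \emph{modulus} for a homeomorphism $h$ between boundaries if $(\xi|\eta)\geq\nu(n)$ implies $(h\xi|h\eta)\geq n$, and the same holds for $h^{-1}$. Here $(\cdot|\cdot)$ is the Gromov product at the identity. Homeomorphisms induced by quasi-isometries have linear moduli.

\begin{alphcorollary}\label{cor:modulus}
There are torsion-free hyperbolic groups whose boundaries are homeomorphic, but such that no homeomorphism between the boundaries has a computable, or even a hyperarithmetical, modulus.
\end{alphcorollary}

These results belong to the tradition of unrecognisability theorems begun by Markov \cite{Mar}. For boundaries, Barrett \cite{Bar} solved a relative version of Epstein's question on computing \v Cech cohomology, and a recent preprint \cite{SC} shows that simple connectivity of the boundary is undecidable. Completeness at the level $\Sigma^1_1$ is known for the isomorphism of computable torsion-free abelian groups \cite{DM} and of automatic structures \cite{KNRS}. We know of no earlier result that places a natural problem about hyperbolic groups outside the arithmetical hierarchy.

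Quasi-isometry of finitely presented groups is an arithmetical relation, by K\"onig's lemma. Rigid constructions such as that of \cite{HMM} therefore cannot prove Theorem~\ref{thm:main}, and we need a source of homeomorphisms that do not come from quasi-isometries. We find one in \emph{books}, which are unions of compact $3$-manifolds glued along their boundaries. Given a hyperbolic group $G$ acting on a suitably triangulated book $K$, let $\Gamma(G,K)=W_K\rtimes G$, where $W_K$ is the right-angled Coxeter group with nerve $K$. Let $P(G,K)$ be the compactification of $K$ by $\partial G$. The group $\Gamma(G,K)$ is hyperbolic, and its boundary forgets both the triangulation and the action.

\begin{alphtheorem}\label{thm:flex}
Let $G$ and $G'$ be non-elementary torsion-free hyperbolic groups, acting freely and cocompactly on tidily triangulated books $K$ and $K'$. If the completed books $P(G,K)$ and $P(G',K')$ are homeomorphic and amphichiral, then $\partial\Gamma(G,K)$ and $\partial\Gamma(G',K')$ are homeomorphic.
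\end{alphtheorem}

The terms are defined in Sections~\ref{sec:books} and~\ref{sec:reflection}. Tidiness is a mild strengthening of the flag no-square condition, and amphichirality asks for an orientation-reversing symmetry. The group $\Gamma(G,K)$ is an instance of Davis' reflection trick \cite{Dav}. For finite nerves that are closed manifolds, the analogous statement goes back to Jakobsche and Fischer \cite{Jak,Fis}; see also \cite{PS,Sw}. Our back-and-forth argument is modelled on theirs. The new difficulty is that the branching locus and the copies of $\partial G$ have to be respected, which geodesic retractions fail to do. We replace those retractions with an explicit piecewise linear contraction.

To deduce Theorem~\ref{thm:main}, we take $K$ to be a circle bundle over a $2$-complex. Trivialising the bundle amounts to solving an infinite system of linear equations over $\Z$. The unknowns count Dehn twists, and a homeomorphism may use arbitrarily many of these. This unbounded choice is what allows a solution to select an infinite branch of a tree. When there is no solution, we tell the boundaries apart by a triple cup product.

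Section~\ref{sec:prelims} collects background material, and Section~\ref{sec:equations} constructs the linear systems. Section~\ref{sec:books} proves a uniqueness theorem for infinite connected sums of books. The groups $\Gamma(G,K)$ are introduced in Section~\ref{sec:reflection}, and in Section~\ref{sec:boundary} we identify their boundaries and prove Theorem~\ref{thm:flex}. The hardness assertion of Theorem~\ref{thm:main} is proved in Section~\ref{sec:main}. Section~\ref{sec:moduli} supplies the matching upper bound and Corollary~\ref{cor:modulus}.

\section{Preliminaries}\label{sec:prelims}

\subsection{Computability}

A set is $\Sigma^1_1$ if it has the form $\{n:\exists\mu\in\N^\N\ R(n,\mu)\}$ with $R$ arithmetical. It is $\Pi^1_1$ if its complement is $\Sigma^1_1$, and \emph{hyperarithmetical} if it is both. A $\Sigma^1_1$ set is \emph{complete} if every $\Sigma^1_1$ set is its preimage under a computable function. A \emph{tree} is a non-empty set of finite sequences of natural numbers that is closed under taking initial segments. It is \emph{ill-founded} if it has an infinite branch, and \emph{well-founded} otherwise. We use three theorems of Kleene; see \cite{Sacks}.
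\begin{enumerate}
\item[(K1)] There is a uniformly computable sequence of trees $(T_n)_{n\geq2}$ such that $\{n:T_n\text{ is ill-founded}\}$ is $\Sigma^1_1$-complete. We fix such a sequence.
\item[(K2)] A $\Sigma^1_1$-complete set is not $\Pi^1_1$.
\item[(K3)] If $R$ is arithmetical, then the set of $n$ such that $R(n,\mu)$ holds for some hyperarithmetical $\mu$ is $\Pi^1_1$.
\end{enumerate}

\subsection{Hyperbolic groups}

We use the following standard facts \cite{BH,GMRS}. In a hyperbolic group, the centraliser $C(g)$ of an element is quasiconvex, and it is virtually cyclic if $g$ has infinite order. If the limit sets of two quasiconvex subgroups meet, then their intersection contains an element of infinite order. If the distance from the identity to a sequence of uniformly quasiconvex sets tends to infinity, then the visual diameters of their closures tend to zero. Every orbit in the boundary of a non-elementary group is dense.

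\subsection{Inverse limits and cell-like maps}

Given maps $f_i\colon X_{i+1}\to X_i$, we write $f_{ij}\colon X_j\to X_i$ for their composite. Points of the inverse limit are called \emph{threads}. Let $g_i\colon X_{i+1}\to X_i$ be a second sequence of maps between the same compact metric spaces. We say that $(g_i)$ \emph{shadows} $(f_i)$ if
\[
\dist_\infty(\varphi f_i,\varphi g_i)<2^{-i}
\]
for every $i$ and every composite $\varphi\colon X_i\to X_k$, $k\leq i$, that uses either $f_l$ or $g_l$ at each step. This holds once each $g_i$ is close enough to $f_i$, with a tolerance that depends only on the maps of index less than $i$.

\begin{lemma}[Brown \cite{Brown}]\label{lem:brown}
If $(g_i)$ shadows $(f_i)$, then $\dist_\infty(g_{kj},g_{ki}f_{ij})\leq 2^{1-i}$ for $k\leq i\leq j$. The map $(x_j)_j\mapsto(\lim_jf_{ij}(x_j))_i$ is a homeomorphism $\varprojlim(X_i,g_i)\to\varprojlim(X_i,f_i)$.
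\end{lemma}

\begin{proof}
The estimate follows by replacing one map at a time, and it also holds with $f$ and $g$ exchanged. Hence the limits exist uniformly, and the same formula defines a map in the other direction. Letting $j$ and then $i$ tend to infinity in the estimate shows that the two maps are mutually inverse.
\end{proof}

The next result is the cell-like approximation theorem in low dimensions. We state it using the Poincar\'e conjecture.

\begin{theorem}[\cite{Youngs,Arm,Sieb}]\label{thm:CE}
Let $f\colon M\to N$ be a proper surjection between manifolds without boundary, both of dimension $2$ or both of dimension $3$, whose fibres are contractible polyhedra. Let $\varepsilon\colon N\to(0,\infty)$ be continuous. Then there is a proper homotopy $(f_t)_{t\in[0,1]}$ with $f_0=f$ such that, for $t>0$, the map $f_t$ is a homeomorphism and $\dist(f_t(x),f(x))<\varepsilon(f(x))$.
\end{theorem}

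If $f$ is already a homeomorphism over a neighbourhood of a closed set $A$, we may take $f_1=f$ over $A$. Indeed, apply the theorem over $N-A$ with $\varepsilon$ tending to zero at $A$.

\section{Linear equations over a hyperbolic group}\label{sec:equations}

In this section we encode the trees $T_n$ in the right-hand sides of a single linear system. Let $G$ be a group, let $S_1,S_2,S_3\subset G-\{1\}$ be finite, and let $\hat e\in S_2$. For $r\colon G\to\Z$, the system $\mathcal E(r)$ has integer unknowns $\xi_1(g),\xi_2(g),\xi_3(g)$ and the following equations, for each $g\in G$:
\begin{align}
\xi_i(ga)-\xi_i(g)&=0\qquad(i=1,2,3,\ a\in S_i),\tag{E1}\\
\xi_1(g)+\xi_2(g)+\xi_3(g)&=0,\tag{E2}\\
\xi_1(g\hat e)-\xi_1(g)&=r(g).\tag{E3}
\end{align}
It splits into independent systems, one for each left coset of $H=\langle S_1,S_2,S_3\rangle$.

\begin{proposition}\label{prop:system}
There are a torsion-free hyperbolic group $G$, data $S_1,S_2,S_3,\hat e$ as above, and finite-index normal subgroups $G_n\leq G$ computable from $n$, with the following properties. Write $r_n$ for the indicator function of $G_n$.
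\begin{enumerate}
\item If $T_n$ is ill-founded, then $\mathcal E(r_n)$ has a solution.
\item If $T_n$ is well-founded and $\mathcal E(\lambda r_n)$ has a solution on some coset of $H$, where $\lambda\in\Z$, then $\lambda=0$.
\item The boundary $\partial G$ contains a family of $4$-spheres with dense union, any two of which are joined by a finite chain of members in which consecutive spheres meet.
\end{enumerate}
\end{proposition}

Let $F$ be the free group on $\alpha$ and $\beta$. We first select $n$ by means of a finite quotient of $F$, using a device of B.~H.~Neumann \cite{Neu}. For $n\geq2$, let $\theta_n$ be the action of $F$ on $\Z/(n+1)!$ in which $\alpha$ adds $1$ and $\beta$ is the transposition $(0,n!)$. Put $u_m=[\beta,\alpha^{m!}\beta\alpha^{-m!}]$ for $m\geq 2$. The transpositions $(0,n!)$ and $(k,k+n!)$ fail to commute exactly when $k\equiv\pm n!$. Therefore
\begin{equation}\label{eq:select}
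\theta_n(u_m)\neq1\iff m=n.
\end{equation}

We next build a module, in the spirit of the groups associated to trees in \cite{DM,Riggs}. Consider the free left $\Z F$-module on $e$ and $z$, and put $z_j=(\alpha^j\beta\alpha^{-j}-1)z$ for $j\in\N$. The elements $\alpha^j\beta\alpha^{-j}$ form a free basis of a subgroup, so the graph on $F$ that they define is a forest. Hence any assignment of integers to the elements $fz_j$, where $f\in F$ and $j\in\N$, extends to an additive map $\Z Fz\to\Z$.

Computably assign distinct elements $z_j$ to the symbols $x^n_\sigma$ and $y^n_{\sigma,k}$, where $n\geq2$, $\sigma\in T_n$ and $k\in\N$. Let $M$ be the quotient module defined by the relations
\begin{equation}\label{eq:tree}
y^n_{\sigma,k}=(k+2)\,y^n_{\sigma,k+1}+x^n_\sigma-\sum_{m\leq k,\ \sigma m\in T_n}x^n_{\sigma m},\qquad x^n_\emptyset=(u_n-1)e.
\end{equation}

\begin{lemma}\label{lem:module}
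Let $n\geq 2$ and $f_0\in F$, and let $\rho\colon F\to\Z$ be the indicator function of $\{f:\theta_n(f_0f)=1\}$.
\begin{enumerate}
\item If $T_n$ is ill-founded, there is an additive map $\chi\colon M\to\Z$ with $\chi(fe)=\rho(f)$ for all $f$.
\item If $T_n$ is well-founded and $\chi\colon M\to\Z$ is additive with $\chi(fe)=\lambda\rho(f)$ for all $f$, then $\lambda=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Fix an infinite branch of $T_n$. Put $X_\sigma=1$ on the branch, and $X_\sigma=Y_{\sigma,k}=0$ off it. If $\sigma$ and $\sigma m$ lie on the branch, put $Y_{\sigma,k}=0$ for $k\geq m$, and define $Y_{\sigma,k}$ for $k<m$ by downward recursion in \eqref{eq:tree}. These integers satisfy the first family of relations.

Let $\lambda_f=\rho(fu_n)-\rho(f)$. Set $\chi(fx^n_\sigma)=\lambda_fX_\sigma$ and $\chi(fy^n_{\sigma,k})=\lambda_fY_{\sigma,k}$, and let $\chi$ vanish on all translates of the symbols with superscript other than $n$. By \eqref{eq:select}, all translates of all the relations hold.

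(2) Fix $f\in F$. We show by well-founded induction that $\chi(fx^n_\sigma)=0$. If this holds for the children of $\sigma$, then the integers $X=\chi(fx^n_\sigma)$ and $Y_k=\chi(fy^n_{\sigma,k})$ satisfy $Y_{k+1}=(Y_k-X)/(k+2)$. So $Y_k\to0$. Hence $Y_k=0$ for large $k$, and $X=0$. Taking $f=f_0^{-1}$ now gives $0=\chi(fx^n_\emptyset)=\lambda(\rho(fu_n)-\rho(f))=-\lambda$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:system}]
The group $Q_0=(M\oplus M)\rtimes F$ is finitely generated and recursively presented. By Higman's theorem \cite{Hig} it embeds in a finitely presented group $Q'$. Embed it diagonally in $Q=Q'\times F$, so that the projection $Q_0\to F$ extends to $Q$. Rips' construction \cite{Rips} gives a torsion-free hyperbolic group $R$ and a surjection $R\to Q$ with non-trivial finitely generated kernel.

We enlarge $R$ in order to obtain (3). Let $a_1,\dots,a_l$ be non-trivial generators of $R$. Each $\langle a_i,c\rangle$ is a quasiconvex free subgroup of rank two in $R*\langle c\rangle$. Let $U$ be the fundamental group of a closed hyperbolic $5$-manifold that retracts onto a malnormal quasiconvex free subgroup $A$ of rank two. Such a group exists: every non-elementary torsion-free hyperbolic group has a malnormal quasiconvex free subgroup of rank two \cite{Kap}, and in a standard cocompact arithmetic lattice this is a virtual retract \cite{BHW}.

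Form $G$ by amalgamating $R*\langle c\rangle$ with copies $U_1,\dots,U_l$ of $U$, identifying $A\leq U_i$ with $\langle a_i,c\rangle$. Then $G$ is torsion-free and retracts onto $R$. It is hyperbolic with each $U_i$ quasiconvex, by the combination theorem for edge groups that are quasiconvex on both sides and malnormal on one \cite{BF,KM}. The $U_i$ generate $G$ and all contain $c$, so the spheres $g\,\partial U_i$ satisfy (3).

Let $\pi$ be the composite $G\to R\to Q\to F$, and put $G_n=\ker(\theta_n\pi)$. Write elements of $Q_0$ as $(p,q,f)$, and consider the three finitely generated subgroups defined by $p=0$, by $q=0$ and by $p=q$. Let $S_1,S_2,S_3$ generate their preimages in $R$, chosen so that $S_2$ contains a lift $\hat e$ of $(e,0,1)$. Then $H$ is the preimage of $Q_0$ in $R$.

Fix a coset $g_0H$ and put $f_0=\pi(g_0)$. For $h\in H$ with image $(p,q,f)$, the equations (E1) say exactly that
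\[
\xi_1(g_0h)=\phi_1(p),\qquad \xi_2(g_0h)=\phi_2(q),\qquad \xi_3(g_0h)=\phi_3(p-q)
\]
for some functions $\phi_i\colon M\to\Z$. Then (E2) reads $\phi_1(p)+\phi_2(q)+\phi_3(p-q)=0$. This forces $\chi=\phi_1-\phi_1(0)$ to be additive. Conversely, any additive $\chi$ gives the solution $(\phi_1,\phi_2,\phi_3)=(\chi,-\chi,-\chi)$. Finally, $h\hat e$ has image $(p+fe,q,f)$, so (E3) with $r=\lambda r_n$ reads $\chi(fe)=\lambda\rho(f)$. Lemma~\ref{lem:module} now gives (1) and (2).
\end{proof}

\section{Books and pinches}\label{sec:books}

This section is purely topological. We show that a sufficiently dense infinite connected sum of copies of a book is unique.

\begin{definition}[Book]
A \emph{book} is obtained from a disjoint union $B$ of closed surfaces, the \emph{binding}, and a family of compact connected $3$-manifolds, the \emph{pages}, by identifying the boundary of each page homeomorphically with a union of components of $B$. Each component of $B$ is required to lie on a finite, non-zero number of pages. The \emph{strata} are the components of $B$ and the interiors of the pages. We always assume that they are orientable.

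A \emph{completed book} is a compact metrisable space with a closed subset, its \emph{ideal part}, whose complement is a book. Homeomorphisms of completed books are required to preserve the ideal part and the binding. A completed book is \emph{amphichiral} if some homeomorphism preserves every stratum and reverses its orientation.
\end{definition}

Fix a completed book $P$. A \emph{marked space} is a completed book in which each stratum is assigned a stratum of $P$, called its \emph{type}, and which away from its ideal part is locally homeomorphic to $P$ by maps preserving types. Homeomorphisms of marked spaces will preserve types.

A book is locally modelled on $\R^3$ or on $\R^2\times C_d$, where $C_d$ is the open cone on $d$ points. A \emph{ball} is the image of the closed unit ball of such a model under a chart. Its \emph{type} is the type of its centre. The boundary of a ball is a sphere or a union of $d$ discs with a common boundary, so it is two-dimensional and simply connected. The annulus and disc theorems \cite{Moise,RS}, applied first to the binding and then to each page relative to its boundary, give the following facts.
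\begin{enumerate}
\item[(B1)] If $D_0\subset\inte D$ are balls of the same type, then $D-\inte D_0\cong\partial D\times[0,1]$.
\item[(B2)] A homeomorphism between two balls centred in the same stratum extends to the whole marked space, provided that it preserves the orientation of that stratum. In particular, any two such balls are ambiently equivalent.
\end{enumerate}

\begin{definition}[Pinch]
Let $X$ be a marked space, and let $D\subset X$ and $D'\subset P$ be balls of the same type. Put $E=P-\inte D'$. Use a homeomorphism $\partial D\to\partial D'$ to form the marked space
\[
X'=(X-\inte D)\cup(\partial D\times[0,1])\cup E.
\]
The associated \emph{elementary pinch} $X'\to X$ is the identity on the first set, is radial on the second, and collapses $E$ to the centre of $D$. We call this point the \emph{centre} of the pinch. A \emph{pinch} is a finite composite of elementary pinches and homeomorphisms.
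\end{definition}

\begin{lemma}\label{lem:reroot}
Let $X$ and $X_0$ be marked spaces, and suppose that $X$ admits a pinch to $P$. Let $D\subset X$ and $D_0\subset X_0$ be balls of the same type, and glue $X-\inte D$ to $X_0-\inte D_0$ along their boundaries. The resulting space admits a pinch to $X_0$ that is the identity on $X_0-\inte D_0$ and is injective except over the centre of $D_0$.
\end{lemma}

\begin{proof}
In a composite of elementary pinches, we may choose a level in each collar that misses the later centres, and then shrink the later balls. So $X$ is a union of finitely many copies of $P$, each with disjoint open balls removed, glued in the pattern of a tree. By (B2), we may assume that $D$ lies in the interior of one of these pieces. Root the tree at that piece and collapse the pieces one at a time, starting from the leaves and ending with the root.
\end{proof}

\begin{definition}[Dense pinch sequence]
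A \emph{pinch sequence} is an inverse sequence of marked spaces $X_k$ and pinches $c_k\colon X_{k+1}\to X_k$. A point of $X_k$ is \emph{exceptional} if it has more than one preimage in some $X_l$. The sequence is \emph{dense} if, for every $k$, the exceptional points are dense in every stratum of $X_k$.
\end{definition}

There are only countably many exceptional points, and none of them is ideal. If $X_1=P$, then the ideal part of $X_k$ is a finite union of copies of that of $P$. These lift homeomorphically to disjoint subsets of the inverse limit, which we call its \emph{ideal copies}.

\begin{proposition}\label{prop:unique}
If $P$ is amphichiral, then any two dense pinch sequences starting at $P$ have homeomorphic inverse limits.
\end{proposition}

\begin{proof}
The main point is that a dense sequence absorbs any pinch.

\begin{claim*}
Let $(X_k,c_k)$ be dense, let $g\colon X'\to X_1$ be a pinch, and let $\varepsilon>0$. For all large $l$, there is a pinch $h\colon X_l\to X'$ with $\dist_\infty(gh,c_{1l})<\varepsilon$.
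\end{claim*}

It suffices to find one such $l$, and we may refine the sequence so that every $c_k$ is elementary. Suppose first that $g$ is elementary, with centre $x$. Choose a ball $D$ centred at $x$ of diameter less than $\varepsilon$, and an exceptional point $x'\in\inte D$ in the stratum of $x$. Let $c_j$ be the first map whose centre lies over $x'$. Then $c_{1j}$ is a homeomorphism over a neighbourhood of $x'$, so this pinch can be performed before the others. That is, $c_{1,j+1}=g'h'$, where $g'$ is an elementary pinch with centre $x'$ and $h'$ is a pinch.

By (B1), each of $g^{-1}(D)$ and $g'^{-1}(D)$ is the complement in $P$ of an open ball of the same type as $D$, with its boundary identified with $\partial D$. By (B2) and amphichirality, they are homeomorphic relative to $\partial D$. Extend by $g^{-1}g'$ to a homeomorphism $\theta$ from the domain of $g'$ to $X'$. Then $h=\theta h'$ is as required.

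In general, write $g=g_1g_2$, where $g_1\colon X''\to X_1$ is elementary. Choose a pinch $h_1\colon X_l\to X''$ with $\dist_\infty(g_1h_1,c_{1l})<\varepsilon/2$. The sequence $X''\leftarrow X_l\leftarrow X_{l+1}\leftarrow\cdots$ is dense, since $h_1$ is a homeomorphism over the complement of a finite set. The claim follows by induction on the number of factors of $g$ and the uniform continuity of $g_1$.

Now let $(X_k)$ and $(X'_k)$ be the given sequences. Start with the identity $X'_1\to X_1$, and apply the claim alternately to tails of the two sequences. This produces pinches
\[
X_{k_1}\leftarrow X'_{l_1}\leftarrow X_{k_2}\leftarrow X'_{l_2}\leftarrow\cdots
\]
whose composites $X_{k_{i+1}}\to X_{k_i}$ and $X'_{l_{i+1}}\to X'_{l_i}$ shadow the original bonding maps. By Lemma~\ref{lem:brown}, the limit of this sequence is homeomorphic to both given limits.
\end{proof}

\section{Reflection groups over books}\label{sec:reflection}

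\subsection{Definition and basic properties}

We write $\st(v)$ and $\lk(v)$ for the closed star and the link of a vertex.

\begin{definition}[Tidy triangulation]
A triangulation of a book $K$ is \emph{tidy} if:
\begin{enumerate}
\item[(T1)] it is flag and has no induced $4$-cycles;
\item[(T2)] the binding $B$ is a full subcomplex;
\item[(T3)] for every vertex $v\notin B$, the neighbours of $v$ in $B$ are pairwise adjacent.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:tidy}
Given a finite simplicial complex of dimension $3$ and a subcomplex $B$, one can compute a subdivision that satisfies \textup{(T1)--(T3)}. These conditions pass to covering spaces.
\end{lemma}

\begin{proof}
After a barycentric subdivision, the double of the complex along $B$ is simplicial. Przytycki and \'Swi\k{a}tkowski \cite{PS} show that replacing each simplex of a $3$-complex by a fixed pattern gives a subdivision satisfying (T1). Do this symmetrically in the two halves of the double. Then $B$ is full, since otherwise a simplex and its mirror image would have the same vertices. So each half is full and satisfies (T1). A failure of (T3) at $v$ would give an induced $4$-cycle through $v$ and its mirror image.

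Cycles of length $3$ or $4$ in a cover project to cycles of the same length, and their fillings lift. This gives (T1) in the cover, and the other two conditions are local.
\end{proof}

\begin{convention}
Until the end of Section~\ref{sec:boundary}, $G$ is any non-elementary torsion-free hyperbolic group. It acts freely, cocompactly and simplicially on a tidily triangulated book $K$, preserving the binding.
\end{convention}

The completed book $P=P(G,K)$ is $K\sqcup\partial G$, with ideal part $\partial G$. Fix a compact set $\Phi$ whose translates cover $K$. A sequence $x_i\in g_i\Phi$ converges to $\xi\in\partial G$ exactly when $g_i\to\xi$.

Let $V$ be the vertex set of $K$, and let $W$ be the right-angled Coxeter group on $V$, in which adjacent vertices commute. Put $\Gamma=\Gamma(G,K)=W\rtimes G$. It is generated by $G$ and a finite set $V_0\subset V$ of orbit representatives.

\begin{lemma}\label{lem:hyp}
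The group $\Gamma$ is hyperbolic, and $G$ is quasiconvex in it.
\end{lemma}

\begin{proof}
The group $\Gamma$ acts on the Cayley graph of $(W,V)$ with finitely many orbits of edges and finite edge stabilisers. The vertex stabilisers are the conjugates of $G$. This graph is the $1$-skeleton of the Davis complex, a finite-dimensional CAT(0) cube complex whose links have no induced $4$-cycles. It is therefore hyperbolic \cite{Gro,Gen}.

A circuit of length $n$ is the boundary modulo $2$ of at most $n^2$ squares, which may be taken to be connected through shared edges. Each edge lies in finitely many squares, since $K$ is locally finite. So each edge lies in finitely many circuits of length $n$. Thus $\Gamma$ is hyperbolic relative to $G$ \cite{Bow}, and hence hyperbolic \cite{Osin}. The subgroup $G$ is a retract.
\end{proof}

A \emph{reflection} is a conjugate in $W$ of an element of $V$. For a reflection $v$, let $H_v\subset W$ be the associated half-space that does not contain $1$. Let $\Lambda_v\subset\partial\Gamma$ be the limit set of $H_vG$. It contains $w\,\partial G$ for each $w\in H_v$.

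\begin{lemma}\label{lem:halfspaces}
The following hold.
\begin{enumerate}
\item For each $\varepsilon>0$, the closure of $H_vG$ has visual diameter less than $\varepsilon$ for all but finitely many $v$.
\item If $v$ and $v'$ do not commute and $H_v\cap H_{v'}=\emptyset$, then $\Lambda_v\cap\Lambda_{v'}=\emptyset$.
\item If $w\in W-H_v$, then $w\,\partial G\cap\Lambda_v=\emptyset$. In particular, the sets $w\,\partial G$ are pairwise disjoint.
\end{enumerate}
\end{lemma}

\begin{proof}
In the Cayley graph of $\Gamma$, the edges that leave $H_vG$ are the edges $\{\gamma,\gamma v_0\}$ with $v_0\in V_0$ and $\gamma v_0\gamma^{-1}=v$. Distinct elements of $V_0$ are not conjugate, so these $\gamma$ form a single left coset of some $C(v_0)$. Call this coset the \emph{wall} of $v$. Its limit set is that of $C(v)$. The walls are uniformly quasiconvex, and hence so are the sets $H_vG$. Only finitely many walls meet a given ball, which proves (1).

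Suppose that $\xi\in\Lambda_v$ is also a limit point of the complement of $H_vG$. Geodesics between points near $\xi$ on opposite sides cross the wall near $\xi$, so $\xi$ lies in the limit set of $C(v)$.

If (2) fails, then $v$ and $v'$ therefore commute with an element $\gamma$ of infinite order. Since $C(\gamma)$ is virtually cyclic, $\gamma$ and $vv'$ have a common non-trivial power. This is impossible, as $v$ inverts $vv'$. If (3) fails, then some non-trivial $g\in G$ commutes with $w^{-1}vw$. So $g$ preserves the finite set of vertices that occur in a reduced word for $w^{-1}vw$. This is impossible, as $G$ is torsion-free and acts freely.
\end{proof}

\subsection{Doubling}\label{sec:doubling}

Let $s$ be a vertex of $K$ with link $L$. The \emph{double of $K$ at $s$} consists of two copies of the full subcomplex on $V-\{s\}$, glued along $L$. We call these the \emph{old} and \emph{new halves}. We say that $s$ is \emph{ready} if $s\in B$, or if $s$ is at edge distance at least $3$ from $B$.

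\begin{lemma}\label{lem:double}
The double at a ready vertex is a tidily triangulated book. Any vertex becomes ready after finitely many doublings at other vertices that lie in the binding.
\end{lemma}

\begin{proof}
Let $s$ be ready. By (T2), its star meets each page containing $s$ in a $3$-ball, which either lies in the interior or meets the boundary in a disc. So the star of $s$ is a ball, and the double is a book. The double is flag, and its binding is full. An induced $4$-cycle not contained in either half would give one through $s$ in $K$.

Only the vertices $v\in L-B$ acquire new neighbours. If $s\notin B$, they have no neighbours in the binding, before or after doubling. If $s\in B$, then (T3) shows that the neighbours of $v$ in $B$ lie in $\st(s)$. So doubling simply deletes $s$ from this set of neighbours. This proves (T3).

Now let $v\notin B$. Double at the neighbours of $v$ in the binding, one at a time, until there are none. Then do the same for each of the finitely many neighbours of $v$. In this second phase the link of $v$ does not change, so the process terminates with $v$ ready.
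\end{proof}

By a diagonal argument, we may fix a sequence $K=K_1,K_2,\dots$, where $K_{k+1}$ is the double of $K_k$ at a ready vertex $s_k$, such that \emph{every vertex of every $K_k$ is equal to some $s_j$ with $j\geq k$}. Here each vertex other than $s_k$ is identified with its copy in the old half.

We recall the algebraic meaning of doubling \cite{Dav}. The vertex set $V_k$ of $K_k$ is the Coxeter generating set of a reflection subgroup of $W$. The new vertices of $K_{k+1}$ are the reflections $s_kts_k$ with $t\in V_k-\st(s_k)$, and their half-spaces are contained in $H_{s_k}$. If $v,v'\in V_k$ are distinct and not adjacent, then they do not commute and $H_v\cap H_{v'}=\emptyset$. If they are adjacent, then $H_v\cap H_{v'}\neq\emptyset$. The sets $C_k=W-\bigcup_{v\in V_k}H_v$ satisfy $C_1=\{1\}$ and $C_{k+1}=C_k\sqcup s_kC_k$. By our choice of sequence they exhaust $W$, and each reflection lies in only finitely many $V_k$.

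Performing the same doublings on $P$ gives marked spaces $P=P_1,P_2,\dots$. The book underlying $P_k$ is $K_k$, and we identify its ideal part with $\bigsqcup_{w\in C_k}w\,\partial G\subset\partial\Gamma$.

\section{The boundary as a limit of pinches}\label{sec:boundary}

The goal of this section is the following description of $\partial\Gamma$.

\begin{theorem}\label{thm:limit}
The boundary $\partial\Gamma(G,K)$ is homeomorphic to the limit of a dense pinch sequence starting at $P(G,K)$. The ideal copies correspond to the translates of $\partial G$.
\end{theorem}

We first construct maps $f_k\colon P_{k+1}\to P_k$ that contract enough for their limit to be $\partial\Gamma$. We then approximate these by pinches.

\subsection{A contracting sequence}

Realise $K_k$ as the set of $y\in[0,1]^{V_k}$ whose support is a simplex and which satisfy $\max_vy_v=1$. Give it the length metric induced by the supremum norm. If $y_v=1$, then $y$ is within distance $1$ of $v$. Adjacent vertices are within distance $2$ of each other.

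Write $s=s_k$ and $L=\lk(s)$. For $y$ in the new half of $K_{k+1}$ and a vertex $u\in L$, put
\[
m=\max\{y_t:t\text{ new}\},\qquad d_u=m-\max\{y_t:t\text{ new and not adjacent to }u\},
\]
where $\max\emptyset=0$. Define $f=f_k$ on the new half by
\begin{equation}\label{eq:f}
f(y)_s=m,\qquad f(y)_u=\max\Big\{y_u,\ \frac{2y_u+d_u}{3}\Big\}\quad(u\in L),
\end{equation}
with all other coordinates zero. On the old half, let $f$ be the identity. The two definitions agree on $L$.

Note that $y_u>0$ implies $d_u=m$. Suppose that $m>0$, and choose a new vertex $t$ with $y_t=m$. Then every $u\in L$ with $f(y)_u>0$ is adjacent to $t$. These vertices are pairwise adjacent by (T1), so $f(y)$ lies in $\st(s)$. All but a finite subcomplex of the new half is sent to $s$. So $f$ extends continuously to $P_{k+1}\to P_k$, sending the new ideal points to $s$. By \eqref{eq:f}, for $y\in K_{k+1}$ we have
\begin{equation}\label{eq:ones}
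f(y)_s=1\iff y_t=1\text{ for some new }t,\qquad f(y)_v=1\iff y_v=1\quad(v\neq s).
\end{equation}

\begin{lemma}\label{lem:contract}
Let $x_j\in K_j$ satisfy $f_j(x_{j+1})=x_j$ for $j\geq i$. Let $x'_j\in K_j$ be any points with $\dist(x_j,x'_j)\leq4$. Then $f_{ij}(x'_j)\to x_i$.
\end{lemma}

\begin{proof}
Consider a piecewise linear path $y$ of unit speed in the new half of some $K_{k+1}$. Almost everywhere that $y_u>0$, we have $f(y)_u=\max\{y_u,(2y_u+m)/3\}$. This has speed at most $1$, and at most $2/3$ where $m=1$. Almost everywhere that $y_u=0$, we have $f(y)_u=d_u/3$, which has speed at most $2/3$. The coordinate $m$ has speed at most $1$, and speed $0$ almost everywhere that $m=1$. Thus $f_k$ does not increase lengths, and it multiplies speed by at most $2/3$ almost everywhere over the set $\{z\in K_k:z_{s_k}=1\}$.

Choose times $i=j_0<j_1<\cdots$ such that each of the finitely many vertices of $K_{j_p}$ within distance $5$ of $x_{j_p}$ is doubled at a time in $[j_p,j_{p+1})$. Let $j\geq j_q$, and let $\gamma$ be a path of length at most $4$ from $x_j$ to $x'_j$. For $p<q$, each point of the image of $\gamma$ in $K_{j_p}$ has coordinate $1$ at one of these vertices. By \eqref{eq:ones}, the corresponding point at each later level has the same property until that vertex is doubled. So length shrinks by a factor of at least $3/2$ between levels $j_{p+1}$ and $j_p$. Hence $\dist(x_i,f_{ij}(x'_j))\leq4(2/3)^q$.
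\end{proof}

\begin{proposition}\label{prop:limitf}
There is a homeomorphism $\varprojlim(P_k,f_k)\to\partial\Gamma$ that is the identity on each $w\,\partial G$.
\end{proposition}

\begin{proof}
For $x\in P_k$, let $A_k(x)=\{x\}$ if $x$ is ideal, and let $A_k(x)=\bigcup_{x_v=1}\Lambda_v$ otherwise. By \eqref{eq:ones}, we have $A_{k+1}(x)\subset A_k(f_k(x))$. In the second case, the sets $\Lambda_v$ in the union meet pairwise. Each reflection lies in only finitely many $V_k$, so Lemma~\ref{lem:halfspaces}(1) shows that the diameters of the sets $A_k(x)$ tend to zero uniformly. A thread $x=(x_k)$ therefore determines a single point $\Theta(x)\in\bigcap_kA_k(x_k)$.

If vertices $v$ of $K_k$ converge to an ideal point, then their walls pass arbitrarily close to that point. So the sets $\Lambda_v$ converge to it as well. Hence $\{(x,\xi):\xi\in A_k(x)\}$ is closed for each $k$, and $\Theta$ is continuous. Its image is closed and contains every $w\,\partial G$, so $\Theta$ is surjective.

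Suppose that $\Theta(x)=\Theta(x')$. If some $x_k$ or $x'_k$ is ideal, then $x_k=x'_k$ by Lemma~\ref{lem:halfspaces}(3). Ideal points have unique preimages, so $x=x'$. Otherwise, Lemma~\ref{lem:halfspaces}(2) gives, for each $k$, equal or adjacent vertices $v,v'$ with $(x_k)_v=(x'_k)_{v'}=1$. Thus $\dist(x_k,x'_k)\leq4$, and $x=x'$ by Lemma~\ref{lem:contract}.
\end{proof}

\subsection{Approximation by pinches}

Identify the new half with the full subcomplex on the vertices other than $s$. Formula \eqref{eq:f} then defines a map $f$ from this subcomplex to $\st(s)$, for any vertex $s$ of any complex satisfying (T1). Let $O=\st(s)-L-\{s\}$ be the punctured open star.

\begin{lemma}\label{lem:fibres}
Let $N$ be a triangulated closed manifold of dimension $2$ or $3$ satisfying \textup{(T1)}, and let $s$ be a vertex of $N$. Then the fibres of $f$ over $O$ are contractible polyhedra.
\end{lemma}

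\begin{proof}
Let $N'$ be the full subcomplex on the vertices outside $\st(s)$. For a simplex $\beta$ of $N'$, let $\tau(\beta)$ be the set of vertices of $L$ adjacent to every vertex of $\beta$. By (T1) this is a simplex, possibly empty, and $\tau$ reverses inclusions. For $b\in N'$, put
\[
\psi(b)_u=1-\max\{b_t:t\text{ not adjacent to }u\}\qquad(u\in L).
\]
Writing $\beta_\lambda=\{t:b_t>\lambda\}$, we have $b=\int_0^1\mathbf 1_{\beta_\lambda}\,d\lambda$ and $\psi(b)=\int_0^1\mathbf 1_{\tau(\beta_\lambda)}\,d\lambda$. So $\psi$ is the simplicial map of order complexes induced by $\tau$.

Let $z\in O$ and $f(y)=z$. Then $m=z_s>0$. The pair $(y_u,d_u)$ lies on the arc $(\{0\}\times[0,m])\cup([0,1]\times\{m\})$, which \eqref{eq:f} maps bijectively to $[0,1]$. So $z$ determines every $y_u$ and $d_u$. The remaining coordinates of $y$ form $mb$, where $b$ is an arbitrary point of $N'$ with $\psi(b)=(d_u/m)_u$. This vector is non-zero, as $z\neq s$. It therefore suffices to show that the fibres of $\psi$ over non-zero points are contractible.

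Such a point lies in the open simplex given by a chain $\sigma_0\supsetneq\dots\supsetneq\sigma_r$ with $\sigma_0\neq\emptyset$. Let $\Phi_i$ be the fibre over an interior point of the face $\sigma_0\supsetneq\dots\supsetneq\sigma_i$. Then $\Phi_0$ is the order complex of $\tau^{-1}(\sigma_0)$. Forgetting the last factor gives a piecewise linear map $\Phi_i\to\Phi_{i-1}$ of compact polyhedra. Its fibres are the order complexes of the posets
\[
\{\beta'\supset\beta:\tau(\beta')=\sigma_i\},\qquad\text{where }\tau(\beta)=\sigma_{i-1}.
\]
Such a map is a homotopy equivalence when its fibres are contractible \cite{Smale}. So it is enough to show that $\tau^{-1}(\sigma_0)$ and these posets are contractible.

Each of them is the poset of simplices of a sphere $S$ that do not lie in a union $A$ of vertex stars of $S$.
\begin{itemize}
\item For $\tau^{-1}(\sigma_0)$, take $S=\lk(\sigma_0)$, and use the stars of $s$ and of its neighbours in $S$.
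\item For the other posets, take $S=\lk(\beta\cup\sigma_i)$, and use the stars of the vertices of $\sigma_{i-1}-\sigma_i$.
\end{itemize}
In both cases $S$ has dimension at most $2$ and satisfies (T1). The stars of pairwise adjacent vertices intersect in a cone. If a subfamily contains the stars of two non-adjacent vertices, then we are in the first case, and (T1) shows that its intersection is a cone with apex $s$. By the nerve lemma, $A$ is contractible. Hence so is $S-A$, which deformation retracts to the order complex in question.
\end{proof}

\begin{proposition}\label{prop:approx}
Each $f_k$ is a uniform limit of pinches that are the identity on the old half and are injective except over $s_k$.
\end{proposition}

\begin{proof}
By induction, we may assume that $P_k$ admits a pinch to $P$. We drop the index $k$ and consider $f$ on the new half.

\smallskip
\emph{Step 1: $f$ respects the pages and the binding.} Suppose that $m>0$, that $y_t=m$ for a vertex $t\notin\st(s)$, and that $f(y)_u>0$ for some $u\in L$. Then $t$ is adjacent to $u$. If $t\in B$, then $s\in B$ because $s$ is ready, and then $u\in B$ by (T3). So $s$, $u$ and $t$ lie in a single component of $B$. If instead $t$ is interior to a page, then $u$ lies in that page. So does $s$: this is clear if $u\notin B$, and otherwise $s$ and $u$ lie in the same component of $B$.

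Consequently, let $X$ be a page or a component of $B$. It is a full subcomplex. If $s\notin X$, then $f(X)=\{s\}$. If $s\in X$, then $f$ restricts on $X$ to the map \eqref{eq:f} for the complex $X$.

\smallskip
\emph{Step 2: these restrictions have contractible fibres over $O$.} For a component of $B$, this is Lemma~\ref{lem:fibres}. For a page $X$ containing $s$, the double $N$ of $X$ along its boundary is a closed manifold. It satisfies (T1) by (T2) and (T3), and it is a tidy book with two copies of $X$ as pages. So Step 1 applies to $N$. If $s\notin\partial X$, the fibres in $X$ equal those in $N$. If $s\in\partial X$, then the fold $N\to X$ commutes with $f$, so the fibres in $X$ are retracts of those in $N$. In both cases Lemma~\ref{lem:fibres} applies.

\smallskip
\emph{Step 3: approximation over $O$.} The map $f^{-1}(O)\to O$ is proper. Apply Theorem~\ref{thm:CE} to its restriction to the binding, obtaining a homotopy $(f_t)$. For each page, attach an external collar to the boundary of the domain and of the target, and extend $f$ over the collars by $(f_t)$. The extension has contractible fibres, and it is a homeomorphism over the open collar. Approximate it by a homeomorphism that agrees with it over the outer half of the collar. Then absorb the collars into thin internal ones.

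The resulting homeomorphisms all equal $f_1$ on the binding. They combine to give a type-preserving homeomorphism $f^{-1}(O)\to O$ that approximates $f$ to within any prescribed positive continuous function on $O$. Choose this function to tend to zero at $L$ and at $s$. Extending by $f$, we obtain a map $g\colon P_{k+1}\to P_k$ close to $f$. It is the identity on the old half, and it is a homeomorphism over $P_k-\{s\}$.

\smallskip
\emph{Step 4: the pinch.} Let $D\subset\st(s)$ be a small concentric ball. Then $g^{-1}(D)$ is obtained from the new half by removing an initial part of a collar of $L$. So it is homeomorphic to $P_k-\inte\st(s)$. By Lemma~\ref{lem:reroot}, we may redefine $g$ over $D$ to make it a pinch that is injective except over $s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
Choose pinches $c_k$ as in Proposition~\ref{prop:approx} that shadow the $f_k$. By Lemma~\ref{lem:brown} and Proposition~\ref{prop:limitf}, their inverse limit is $\partial\Gamma$, and the ideal copies are the translates of $\partial G$. It remains to check density.

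A non-empty open subset of a page of $P_k$, disjoint from the binding, has non-empty open preimage in $\partial\Gamma$. This preimage meets a translate of $\partial G$, which is collapsed to a point in $P_k$. So the open set contains an exceptional point.

Now let $B_k$ be a component of the binding of $P_k$. For $j>k$, let $B_j$ be the component of the binding of $P_j$ that contains the old part of $B_{j-1}$. Both $f_j$ and $c_j$ map $B_{j+1}$ onto $B_j$. Every vertex $v$ of $B_j$ is fixed by the later maps until it is doubled. So $c_{kj}(v)$ is an exceptional point of $B_k$.

Given $x\in B_k$ and $i\geq k$, choose $x_i\in B_i$ with $c_{ki}(x_i)=x$. Extend it to an $f$-thread $x_j\in B_j$ for $j\geq i$, and choose vertices $v_j\in B_j$ within distance $1$ of $x_j$. By Lemma~\ref{lem:contract}, we have $f_{ij}(v_j)\to x_i$. Lemma~\ref{lem:brown} then gives $\limsup_j\dist(c_{kj}(v_j),x)\leq2^{1-i}$. As $i$ is arbitrary, $x$ is a limit of exceptional points of $B_k$.
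\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flex}]
Identify $P(G',K')$ with $P(G,K)$, and combine Theorem~\ref{thm:limit} with Proposition~\ref{prop:unique}.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

From now on $G$, $G_n$ and $r_n$ are as in Proposition~\ref{prop:system}. We also put $G_0=G$ and $r_0=0$, and we let $n$ range over $0,2,3,\dots$.

\subsection{The construction}

We build a $2$-complex $Y$ from the left-hand sides of the equations. Take one circle $S^1=\R/\Z$ for each unknown. For each equation, take a compact connected oriented surface with one boundary circle for each unknown that occurs in it. Attach that boundary circle with degree equal to the coefficient $\pm1$. The surfaces are planar, except that for each equation (E2) we attach two surfaces, one of genus $0$ and one of genus $1$. The group $G$ acts freely and cocompactly on $Y$, and the components of $Y$ correspond to the cosets of $H$.

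Next we build a circle bundle $K^n\to Y$ from the right-hand side $r_n$. Its binding has a torus $S^1\times S^1$ for each unknown. Its pages are the products $S\times S^1$, where $S$ is one of the surfaces above. Suppose that $S$ corresponds to the equation $\sum_j\eta_j\xi_j=\rho$. Glue its $j$-th boundary torus to the torus of $\xi_j$ by
\[
(\theta,\phi)\mapsto(\eta_j\theta,\ \phi-\rho_j\theta),\qquad\text{where }\rho_1=\rho\text{ and }\rho_j=0\text{ for }j>1.
\]
Then $K^n$ is a book, and $K^0=Y\times S^1$. The group $G_n$ acts freely and cocompactly on $K^n$.

Triangulate $K^n/G_n$ as in Lemma~\ref{lem:tidy}, and lift the triangulation. Put
\[
P^n=P(G_n,K^n)=K^n\sqcup\partial G,\qquad \Delta_n=\Gamma(G_n,K^n).
\]
Let $\Gamma_n$ be the kernel of the map $\Delta_n\to(\Z/2)^{V_0}$ that kills $G_n$ and sends each vertex to its orbit. Every finite subgroup of $\Delta_n$ is conjugate into the subgroup generated by the vertices of a simplex, and these vertices lie in distinct orbits. So $\Gamma_n$ is a torsion-free hyperbolic group with $\partial\Gamma_n=\partial\Delta_n$.

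The space $P^n$ is connected, since $\partial G$ is connected and every component of $K^n$ accumulates on it. By Theorem~\ref{thm:limit}, $\partial\Gamma_n$ is connected, so $\Gamma_n$ is one-ended.

The quotient $K^n/G_n$ is assembled from finitely many kinds of blocks according to the finite group $G/G_n$, so its triangulation is computable from $n$. The group $\Delta_n$ is obtained from $G_n*(\ast_{V_0}\Z/2)$ by adding one commutator relation for each orbit of edges. The Reidemeister--Schreier process therefore computes a finite presentation of $\Gamma_n$ from $n$.

\subsection{Ill-founded trees}

\begin{proposition}\label{prop:yes}
If $T_n$ is ill-founded, then $\partial\Gamma_n$ is homeomorphic to $\partial\Gamma_0$.
\end{proposition}

\begin{proof}
Fix a solution of $\mathcal E(r_n)$. On the torus of an unknown with value $\xi$, define a map to $S^1$ by $(\theta,\phi)\mapsto\phi+\xi\theta$. In the coordinates of a page $S\times S^1$, this is $\phi+(\eta_j\xi_j-\rho_j)\theta$ on the $j$-th boundary torus. The integers $\eta_j\xi_j-\rho_j$ sum to zero. So the map extends over the page as $(x,\phi)\mapsto\phi+w(x)$ for some $w\colon S\to S^1$.

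We obtain a bundle isomorphism $K^n\to Y\times S^1$ covering the identity of $Y$. It extends by the identity of $\partial G$ to a homeomorphism $P^n\to P^0$. The map $\phi\mapsto-\phi$ shows that $P^0$ is amphichiral. Now apply Theorem~\ref{thm:flex}.
\end{proof}

\subsection{Well-founded trees}

Using Theorem~\ref{thm:limit}, write $\partial\Gamma_n$ as the limit of a sequence of elementary pinches $c_k\colon X_{k+1}\to X_k$ with $X_1=P^n$. Let $p_k\colon\partial\Gamma_n\to X_k$ be the projections. Let $J$ be the ideal copy coming from $X_1$, so that $\partial\Gamma_n-J=p_1^{-1}(K^n)$. We first show that ideal copies can be recognised topologically.

\begin{lemma}\label{lem:recognise}
Any homeomorphism $\partial\Gamma_0\to\partial\Gamma_n$ maps ideal copies onto ideal copies.
\end{lemma}

\begin{proof}
Let $S$ be a $4$-sphere in either boundary, and choose $k$ so that $p_k(S)$ is not a point. Suppose that $p_k(S)$ contains a non-ideal point. Choose a small ball around this point that does not contain $p_k(S)$ and whose boundary misses the countably many exceptional points. That boundary lifts homeomorphically to a closed two-dimensional set, which separates $S$. But no closed set of dimension at most $2$ separates a $4$-sphere \cite{HW}. So $S$ lies in an ideal copy.

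By Proposition~\ref{prop:system}(3), it follows that the homeomorphism maps each ideal copy into a single ideal copy. The same is true of its inverse.
\end{proof}

We say that $\partial\Gamma_n$ has property $(*)$ if there are \v Cech classes $u_1,u_2,u_3\in\cH^1(\partial\Gamma_n-J;\Z)$ and a compact set $C$, disjoint from every ideal copy, such that $u_1u_2u_3$ is non-zero on $C$.

\begin{lemma}\label{lem:star}
The boundary $\partial\Gamma_0$ has property $(*)$.
\end{lemma}

\begin{proof}
The two surfaces attached for one equation (E2) form a closed orientable surface $\Sigma\subset Y$. Collapsing the complement of a handle in the genus one surface gives a map $Y\to T^2$ of degree one on $\Sigma$. Its product with $S^1$ is a map $K^0\to T^3$ of degree one on $N_1=\Sigma\times S^1$. Pull back a basis of $H^1(T^3)$ to classes $u_1,u_2,u_3$ on $\partial\Gamma_0-J$.

We construct closed orientable $3$-manifolds $N_k\subset X_k$, each a union of two pages of the same types as those of $N_1$. If the centre of $c_k$ is not in $N_k$, let $N_{k+1}$ be the preimage of $N_k$. Otherwise, let $N_{k+1}$ be the connected sum of $N_k$ with the copy of $N_1$ in the new summand. In both cases $N_{k+1}\to N_k$ has degree $\pm1$. So $C=\varprojlim N_k$ misses every ideal copy, and $H^3(N_1)\to\cH^3(C)$ is an isomorphism. Hence $u_1u_2u_3$ is non-zero on $C$.
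\end{proof}

\begin{lemma}\label{lem:nostar}
If $T_n$ is well-founded, then $\partial\Gamma_n$ does not have property $(*)$.
\end{lemma}

\begin{proof}
We first observe that
\begin{equation}\label{eq:vanish}
\text{every product of three classes in }H^1(K^n)\text{ is zero.}
\end{equation}
Indeed, suppose that a class takes the value $\lambda$ on the fibres over some component of $Y$. Let $\xi$ denote its value on the curve $\phi=0$ in the torus of each unknown. The boundary of $S\times\{0\}$ is null-homologous in a page, so $\sum_j\eta_j\xi_j=\lambda\rho$. Thus $\mathcal E(\lambda r_n)$ has a solution on a coset of $H$, and $\lambda=0$ by Proposition~\ref{prop:system}(2). By the Gysin sequence, every class in $H^1(K^n)$ is pulled back from the $2$-complex $Y$. This proves \eqref{eq:vanish}.

Let $E_k\subset X_{k+1}$ be the set collapsed by $c_k$. Collapsing the closure of its complement gives a map $q_k\colon X_{k+1}\to E_k/\partial E_k\cong P^n$. Since $\partial E_k$ is connected and simply connected, $q_k$ induces an isomorphism $\cH^1(P^n)\to\cH^1(E_k)$. Let $A\subset X_k$ be a compact set containing the centre of $c_k$. Then $c_k^{-1}(A)/E_k=A$ and $E_k$ is connected, so the exact sequence of the pair gives
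\[
\cH^1(c_k^{-1}A)=c_k^*\cH^1(A)\oplus q_k^*\cH^1(P^n).
\]
The product of a class from one summand with a class from the other is zero, as $(c_k,q_k)$ takes values in the wedge $X_k\vee P^n$.

Now let $R\subset K^n$ be a finite union of pages. By induction and the continuity of \v Cech cohomology,
\[
\cH^1(p_1^{-1}R)=p_1^*H^1(R)\oplus\bigoplus_k(q_kp_{k+1})^*\cH^1(P^n),
\]
where $k$ ranges over the pinches whose centre lies over $R$. Products between distinct summands vanish. The decomposition is compatible with enlarging $R$. So, for a class $u\in\cH^1(\partial\Gamma_n-J)$, the components of $u$ in the groups $H^1(R)$ are compatible. They are therefore the restrictions of a single class in $H^1(K^n)=\operatorname{Hom}(H_1(K^n),\Z)$.

Finally, let $C$ be a compact set that misses every ideal copy, and choose $R\supset p_1(C)$. Each of the maps $p_1$ and $q_kp_{k+1}$ sends $C$ into $K^n$. So the restriction of any product $u_1u_2u_3$ to $C$ is a finite sum of pullbacks of triple products on $K^n$. It vanishes by \eqref{eq:vanish}.
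\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that there is a homeomorphism $\partial\Gamma_0\to\partial\Gamma_n$. It matches ideal copies with ideal copies, by Lemma~\ref{lem:recognise}. The group $\Delta_n$ permutes the ideal copies transitively, so we may assume that the homeomorphism carries $J$ to $J$. It then preserves property $(*)$, and $T_n$ is ill-founded by Lemmas~\ref{lem:star} and~\ref{lem:nostar}. Together with Proposition~\ref{prop:yes}, this shows that
\[
\partial\Gamma_n\cong\partial\Gamma_0\iff T_n\text{ is ill-founded}.
\]
The groups $\Gamma_n$ are one-ended and torsion-free, and their presentations are computable from $n$. By (K1), every $\Sigma^1_1$ set reduces to each of the sets in the statement. Hyperbolicity, torsion-freeness and one-endedness are arithmetical properties of a finite presentation, so these sets are themselves $\Sigma^1_1$ by Lemma~\ref{lem:upper} below.
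\end{proof}

\section{Moduli of continuity}\label{sec:moduli}

It remains to bound the complexity from above. The bound keeps track of moduli, which will give Corollary~\ref{cor:modulus}.

\begin{lemma}\label{lem:upper}
There is an arithmetical relation $R$ such that, for finite presentations of infinite hyperbolic groups $\Gamma$ and $\Gamma'$, the following hold.
\begin{enumerate}
\item If $R(\Gamma,\Gamma',\mu)$ holds for some $\mu\in\N^\N$, then $\partial\Gamma\cong\partial\Gamma'$.
\item If some homeomorphism $\partial\Gamma\to\partial\Gamma'$ has modulus $\nu$, then $R(\Gamma,\Gamma',\mu)$ holds for some $\mu$ computable from $\nu$.
\end{enumerate}
In particular, having homeomorphic boundaries is a $\Sigma^1_1$ relation.
\end{lemma}

\begin{proof}
Let $R(\Gamma,\Gamma',\mu)$ assert that there are maps $a\colon\Gamma\to\Gamma'$ and $a'\colon\Gamma'\to\Gamma$, preserving word length, such that for all $n\in\N$ and $g_1,g_2,g\in\Gamma$,
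\[
(g_1|g_2)\geq\mu(n)\Rightarrow(ag_1|ag_2)\geq n,\qquad |g|\geq\mu(n)\Rightarrow(a'ag\,|\,g)\geq n,
\]
and likewise with the two groups exchanged. Spheres in the word metric are finite. By K\"onig's lemma, such maps exist if and only if they exist on all balls about the identity. So $R$ is arithmetical. The maps $a$ and $a'$ induce mutually inverse continuous maps of boundaries, which proves (1).

For (2), let $h$ have modulus $\nu$. Choose points $\xi_g\in\partial\Gamma$ with $|g|-(g|\xi_g)$ bounded. Let $ag$ be the element of length $|g|$ on a geodesic ray from the identity to $h(\xi_g)$. Define $a'$ in the same way from $h^{-1}$. The four-point inequality shows that the conditions hold with $\mu(n)=\nu(n+c)+n+c$, for a sufficiently large constant $c$. The final assertion follows because every homeomorphism of boundaries has a modulus, by compactness.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:modulus}]
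Suppose that whenever $T_n$ is ill-founded, some homeomorphism $\partial\Gamma_0\to\partial\Gamma_n$ has a hyperarithmetical modulus. By Lemma~\ref{lem:upper}, $T_n$ is then ill-founded if and only if $R(\Gamma_0,\Gamma_n,\mu)$ holds for some hyperarithmetical $\mu$. By (K3), this is a $\Pi^1_1$ condition on $n$, contradicting (K1) and (K2).
\end{proof}

\begin{remark}
Any finite union of quasi-isometry classes is arithmetical. So the hyperbolic groups with boundary $\partial\Gamma_0$ fall into infinitely many quasi-isometry classes.
\end{remark}

\begin{remark}
Our boundaries contain $4$-spheres, which serve only to make the ideal copies recognisable. The three dimensions of the pages are more essential, since they allow Dehn twists on different tori to constrain one another. We do not know the complexity of the homeomorphism problem for boundaries of dimension one or two.
\end{remark}

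\end{document}
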